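\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\size}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ord}{ord}

\title[The Adleman--Manders conjecture over function fields]{The Adleman--Manders conjecture over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

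\begin{abstract}
We prove the analogue of the Adleman--Manders conjecture over every global function field and over its rings of $S$-integers: the sets in $\NP$ are exactly the Diophantine sets with witnesses of polynomial height. We obtain it in a sharp form. A nondeterministic computation of length $T$ can be replaced by a rational point of height $O(T^{1+\epsilon})$ on a fixed variety, and conversely. As a consequence, every rational number $\alpha\geq 1$ is the optimal height exponent of some Diophantine set. The main step is to define the polynomial ring, and the coefficientwise product of polynomials, with witnesses of almost linear height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a listable subset of $\mathbb{Z}^n$. By the theorem of Davis, Putnam, Robinson and Matiyasevich (see \cite{Davis}), $A$ is the set of parameters for which a fixed polynomial equation is soluble. In 1976, Adleman and Manders \cite{AM} proposed a quantitative version, usually written $\mathrm{D}=\NP$: if $A$ is in $\NP$, then solutions with polynomially many digits should suffice. Descriptions of $\NP$ of this kind are known if one also allows bounded universal quantifiers \cite{KH} or digitwise operations \cite{JM}, but the conjecture itself is still used as an unproved hypothesis (see e.g.\ \cite{Pollett}, \cite{Prequad}). The same question can be asked over any global field, with the logarithmic height in place of the number of digits.

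Over global function fields, Hilbert's tenth problem was shown to be undecidable by Pheidas \cite{Pheidas}, Videla \cite{Videla}, Shlapentokh \cite{Shl} and Eisentr\"ager \cite{Eis}. In \cite{Demeyer}, Demeyer proved that listable subsets of $\mathbb{F}_q[t]^n$ are Diophantine over $\mathbb{F}_q[t]$. Recently, for $q\equiv 3\bmod 4$, Pasten and Vidaux \cite{PV} showed that $\mathbb{F}_q[t]$ is Diophantine in the global function fields with constant field $\mathbb{F}_q$, and deduced from Demeyer's theorem that listable sets are Diophantine over these fields (see also \cite{Exist}). These descriptions of listable sets pass through the corresponding theorem for $\mathbb{Z}$, and we know of no earlier result which bounds the heights of the witnesses polynomially in the running time. In this paper, we prove the analogue of the Adleman--Manders conjecture over every global function field, and we determine the best possible exponent in the height bound. The proof does not use the theorems just quoted, and it does not apply to the original conjecture over $\mathbb{Z}$.

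Two features of positive characteristic are responsible for the result. The first is that the Frobenius map moves the coefficients of a polynomial apart without mixing them. The second is the existence of wound unipotent groups, whose rational points have bounded denominators although the groups are affine. We construct families of such groups from Cartier operators. Since these operators act on the digits of exponents, the defining equations can be made to carry out a small program, and we choose the program so that every polynomial is the output of some rational point.

Our results imply in particular the following.

\begin{thm}\label{thm:AM}
Let $\mathcal{R}$ be a global function field, or a ring of $S$-integers in one for a finite non-empty set of places $S$. A set $A\subset \mathcal{R}^n$ is in $\NP$ if and only if there is a finite system of polynomial equations over $\mathcal{R}$, depending on a parameter $a\in \mathcal{R}^n$, which has no solution in $\mathcal{R}$ when $a\notin A$, and which has a solution of height bounded by a polynomial in the height of $a$ when $a\in A$.
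\end{thm}

\subsection{Main Theorem}\label{subsec:main}
We first fix notation. Let $K$ be a global function field of characteristic $p$ with constant field $k=\mathbb{F}_q$. The height $h(x)$ of $x\in K$ is the degree of its divisor of poles, and the \emph{size} of a tuple $a=(a_i)$ is
$$\size{a}:=1+\sum_i h(a_i).$$
Let $\mathcal{R}$ be $K$ or a ring of $S$-integers $\cO_S\subset K$. A \emph{representation} of $A\subset \mathcal{R}^n$ over $\mathcal{R}$ is a finite system of polynomial equations over $\mathcal{R}$, in tuples of variables $x$ and $y$, such that $a\in A$ if and only if the system has a solution $(a,y)$ with coordinates in $\mathcal{R}$. We call such a $y$ a \emph{witness} for $a$, and we write $w(a)$ for the least size of a witness.

To give elements of $K^n$ to a machine, fix $t\in K$ having a simple pole and a simple zero, and a basis $\omega_1=1,\omega_2,\ldots,\omega_d$ of $K$ over $k(t)$. Every $a\in K^n$ can be written as
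\begin{equation}\label{eqn:code}
b\,a_i=\sum_{j=1}^d a_{ij}\,\omega_j,\qquad 1\leq i\leq n,
\end{equation}
with polynomials $b\neq0$ and $a_{ij}$ in $k[t]$ having no common factor. These are unique up to $k^*$. The sequence of their coefficient vectors, ending with the last non-zero one, is a word over the alphabet $k^{nd+1}$, which we call a \emph{code} of $a$. Its length is bounded above and below by constant multiples of $\size{a}$, because $a_{ij}/b$ is the trace of a fixed multiple of $a_i$.

By a \emph{machine for $A$} we mean a nondeterministic multitape Turing machine which accepts exactly the codes of the elements of $A$. We write $\tau(a)$ for the least number of steps in which it accepts a code of $a$. Thus $A$ is in $\NP$ if it has a machine for which $\tau(a)$ is bounded by a polynomial in $\size{a}$.

\begin{thm}\label{thm:main}
Let $A\subset \mathcal{R}^n$ and $\epsilon>0$.
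\begin{enumerate}[label=(\roman*)]
\item For every machine for $A$, there is a representation of $A$ over $\mathcal{R}$ such that
$$w(a)\ll(\size{a}+\tau(a))^{1+\epsilon}\quad\text{for all }a\in A.$$
\item For every representation of $A$ over $\mathcal{R}$, there is a machine for $A$ such that
$$\tau(a)\ll(\size{a}+w(a))^{1+\epsilon}\quad\text{for all }a\in A.$$
\end{enumerate}
\end{thm}

\begin{rem}\hfill
\begin{enumerate}[label=(\roman*)]
\item The implied constants are independent of $a$. They depend on $\epsilon$, and so does the number of unknowns in (i).
\item Nothing is assumed about the growth of $\tau$. Forgetting the bound in (i), one recovers that listable sets are Diophantine, with no condition on $q$.
\item Adleman and Manders allow the equation to have large solutions when $a\notin A$. Our equations have no solutions at all in that case.
\end{enumerate}
\end{rem}

\subsection{The height exponent}
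For $A\subset \mathcal{R}^n$, let $\eta(A)$ be the infimum of the numbers $\alpha\geq1$ for which $A$ has a representation with $w(a)\ll\size{a}^\alpha$. Let $\nu(A)$ be the infimum of the numbers $\alpha\geq 1$ for which $A$ has a machine with $\tau(a)\ll\size{a}^\alpha$. The definition of $\eta(A)$ refers only to rational or integral points on varieties, and it takes into account all varieties which project onto $A$.

\begin{cor}\label{cor:exponent}
We have $\eta(A)=\nu(A)$ for every $A\subset \mathcal{R}^n$. Moreover, for every rational number $\alpha\geq1$ there is a set $A\subset K$ whose exponent over $K$ is $\eta(A)=\alpha$.
\end{cor}

We say that $A\subset K^n$ is \emph{tight} if $\eta(A)=1$ over $K$. Most of the work in proving Theorem \ref{thm:main} goes into two special cases. For polynomials $x=\sum x_it^i$ and $y=\sum y_it^i$, denote by $x\circ y:=\sum x_iy_it^i$ their Hadamard product.

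\begin{thm}\label{thm:tight}
The following sets are tight:
\begin{enumerate}[label=(\roman*)]
\item the ring $k[t]\subset K$;
\item the graph $\{(x,y,x\circ y):\ x,y\in k[t]\}\subset K^3$.
\end{enumerate}
\end{thm}

\subsection{The outline of the paper}
In \S\ref{sec:monomials} we explain how bounds for witnesses are combined, and we treat the images of $t$ under powers of Frobenius. In \S\ref{sec:cartier} we construct the systems of Cartier equations and prove Theorem \ref{thm:tight}(i). In \S\ref{sec:arrays} we view polynomials as arrays and prove Theorem \ref{thm:tight}(ii), first with a large exponent and then with exponent $1+\epsilon$. We deduce Theorem \ref{thm:main} and its consequences in \S\ref{sec:proofs}. Finally, \S\ref{sec:example} displays the simplest of our systems over a rational function field.

\section{Heights and Frobenius monomials}\label{sec:monomials}

Until Corollary \ref{cor:operations}, we only assume that $t\in K$ has a pole of order prime to $p$. Then $K/k(t)$ is separable, say of degree $d$. All representations are over $K$ unless we say otherwise. We put
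$$r:=q^2\geq 4,\qquad \cP:=\{1,r,r^2,\ldots\},\qquad \wp(y):=y^r-y.$$
Note that $x^P=x(t^P)$ for $x\in k[t]$ and $P\in\cP$. Whenever a variable integer $N\geq 0$ occurs in a relation, it stands for the element $t^N\in K$, whose size is $1+dN$.

\subsection{Combining representations}
We have $h(1/x)=h(x)$, and both $h(x+y)$ and $h(xy)$ are at most $h(x)+h(y)$. Hence a fixed rational function of a tuple $a$ has size $O(\size{a})$. The next lemma will be used throughout, often without comment.

\begin{lem}\label{lem:combine}
Let $\kappa\geq1$, and let $A_1,\ldots,A_s$ be sets having representations with $w(\cdot)\ll\size{\cdot}^\kappa$. Let $\phi_1,\ldots,\phi_s$ be tuples of fractions of polynomials over $K$. Let $A$ be the set of $a$ for which there is a $y$ such that each $\phi_i(a,y)$ is defined and lies in $A_i$. If $y$ can always be chosen with $\size{a}+\size{y}\ll\psi(a)$, then $A$ has a representation with $w(a)\ll\psi(a)^\kappa$.
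\end{lem}
\begin{proof}
Take as unknowns $y$, the inverses of the denominators, the values $\phi_i(a,y)$ and their witnesses.
\end{proof}

The bound for the representation of $A_i$ is only needed at the points $\phi_i(a,y)$ for the chosen $y$.

\subsection{Frobenius monomials}
Every pole of an element of $\wp(K)$ has order divisible by $r$, and $h(y)\leq h(\wp(y))$. In particular, the additive group $\wp(K)$ is tight. It contains $x^P-x$ for all $x\in K$ and $P\in\cP$. The idea of using this to define Frobenius orbits is due to Pheidas \cite{Pheidas}, and it was extended to other function fields in \cite{Shl} and \cite{Eis}. We give a version in which the heights of the witnesses are visible.

\begin{lem}\label{lem:monomials}
The set $\{t^P:\ P\in\cP\}$ is tight.
\end{lem}
\begin{proof}
For $\phi\in k(X)$, let $E_\phi$ be the set of $T\in K$ such that $\phi(T)$ is defined and $\phi(T)-\phi(t)\in\wp(K)$. This set is tight and contains $t$, and $T\in E_\phi$ if and only if $T^r\in E_\phi$. We show that our set is a finite intersection of sets $E_\phi$.

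Fix $\ell\geq3$ prime to $p$ and let $E:=E_{X^\ell}$. Let $K'$ be obtained from $K$ by adjoining a root of $Y^r-Y=t^\ell$. Suppose that $T\in E$ is non-constant, and write $T=T_0^{p^m}$ with $T_0\notin K^p$. There is $y\in K'$ with $y=y^r-T^\ell$, and this equation shows inductively that $y=y_0^{p^m}$ for some $y_0\in K'$. Then $(T_0,y_0)$ defines a separable non-constant morphism from the curve of $K'$ to the curve $Y^r-Y=X^\ell$, which has genus $(r-1)(\ell-1)/2\geq2$. By the theorem of de Franchis, there are only finitely many separable non-constant morphisms from a given curve to a given curve of genus at least $2$ (see \cite{Samuel}). Thus $T_0$ lies in a finite set. It follows that the set $\Sigma$ of elements of $E$ which are either constant or not in $K^r$ is finite. Every element of $E$ has the form $T^P$ with $T\in\Sigma$ and $P\in\cP$.

It remains to find, for each $T\in\Sigma\setminus\{t\}$, a function $\phi$ with $T\notin E_\phi$. All but finitely many monic irreducible $\pi\in k[X]$ have the following properties: the zeros of $\pi(t)$ are simple; $\pi(T)\neq0$ and its zeros have order less than $r$; and $T-t$ is a unit at every zero of $\pi(t)$. Take such a $\pi$ and a zero $v$ of $\pi(t)$. The functions
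$$z_1=\frac1{\pi(T)}-\frac1{\pi(t)},\qquad z_2=\frac{T}{\pi(T)}-\frac{t}{\pi(t)}$$
have poles of order less than $r$ at $v$. If both were in $\wp(K)$, then both would be regular at $v$. But $T$ is regular at $v$, and $z_2-Tz_1=(T-t)/\pi(t)$ has a pole there. So we may take $\phi=1/\pi$ or $\phi=X/\pi$.
\end{proof}

\begin{lem}\label{lem:products}
The set $\{(t^M,t^N,t^{MN}):\ M,N\in\cP\}$ is tight.
\end{lem}
\begin{proof}
For positive integers $a,b$, we have $t^a-t^b\in\wp(K)$ if and only if $a/b$ is an integral power of $r$. Indeed, we may assume that neither $a$ nor $b$ is divisible by $r$. If $a\neq b$, then at a pole of $t$ of order prime to $p$ the pole order of $t^a-t^b$ is not divisible by $r$.

Now let $M,N,L\in\cP$. Comparing digits in base $r\geq4$, we see that $(M+2L)/(1+2N)$ is an integral power of $r$ exactly when $L=MN$. So $L=MN$ is equivalent to $t^M(t^L)^2-t(t^N)^2\in\wp(K)$.
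\end{proof}

\section{Cartier operators and the polynomial ring}\label{sec:cartier}

Let $\cO$ and $\cO'$ be the integral closures of $k[t]$ and $k[1/t]$ in $K$. A place is \emph{finite} if it is not a pole of $t$. We write $e_v(x):=\max(0,-\ord_v x)$ for the pole order of $x$ at $v$.

\subsection{Poles of Cartier operators}
Fix $Q\in\cP$ with $Q>1$. Every $x\in K$ is uniquely of the form
\begin{equation}\label{eqn:cartier}
x=\sum_{\delta=0}^{Q-1}t^\delta\,(S_\delta x)^Q,\qquad S_\delta x\in K.
\end{equation}
The Cartier operators $S_\delta$ are $k$-linear and satisfy $S_\delta(z^Qx)=zS_\delta x$. By \eqref{eqn:cartier}, they can be used in a representation at the cost of $Q$ new unknowns for each argument. As in Christol's theorem \cite{Christol}, we think of $S_\delta$ as reading the lowest digit of an exponent in base $Q$:
$$S_\delta(t^e)=\begin{cases}t^{(e-\delta)/Q}&\text{if }e\equiv\delta\bmod Q,\\ 0&\text{otherwise.}\end{cases}$$

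The next estimate says that there is only bounded cancellation in \eqref{eqn:cartier}. For $K=k(t)$ and exponent $p$, it appears in \cite[Proposition 10.2]{Alfaraj} as a bound for the valuations of the form $\sum_i t^ix_i^p$.

\begin{lem}\label{lem:poles}
There is $c\geq1$ such that $e_v(S_\delta x)\leq e_v(x)/Q+c$ for all $x\in K$, all $\delta$ and all finite places $v$.
\end{lem}
\begin{proof}
The ring $\cO$ is a finitely generated module over its subring of $Q$-th powers. Hence there is a non-zero $\theta\in\cO$ with $\theta S_\delta(\cO)\subset\cO$ for all $\delta$. An element of the local ring $\cO_v$ can be written as $x/z^Q$ with $x,z\in\cO$ and $z$ a unit at $v$, so $\theta S_\delta(\cO_v)\subset\cO_v$ as well. Multiplying an arbitrary $x$ by the $Q$-th power of a suitable power of a uniformiser gives
\begin{equation}\label{eqn:poles}
e_v(S_\delta x)\leq\lceil e_v(x)/Q\rceil+\ord_v\theta.
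\end{equation}
Take $c=1+\max_v\ord_v\theta$.
\end{proof}

\subsection{A Diophantine set of integral elements}

\begin{prop}\label{prop:sandwich}
For every $\epsilon>0$ there is a set $\cD$ with $k[t]\subset\cD\subset\cO$, and a representation of $\cD$ such that $w(f)\ll\size{f}^{1+\epsilon}$ for all $f\in k[t]$.
\end{prop}
\begin{proof}
Fix an integer $J\geq1$. Put $R=r^J$ and $Q=rR$, and set aside the digit $\ast:=2R<Q$. Given $T_0,\ldots,T_J\in K$, define $u_\delta$ for $0\leq\delta<2R$ by
$$u_a:=T_0^{\,a}\quad(0\leq a<R),\qquad u_{R+\sum_{j<J}b_jr^j}:=\prod_{j=0}^{J-1}T_{j+1}^{\,Rb_j}\quad(0\leq b_j<r),$$
and consider the operators
$$U:=\sum_{\delta<Q}T_0^{\,\delta}S_\delta,\qquad V:=\sum_{\delta<2R}u_\delta S_\delta.$$
Fix an integer $C>2c$, with $c$ as in Lemma \ref{lem:poles}. Let $\cD$ be the set of $f\in K$ for which there are $T_0,\ldots,T_J\in\{t^P:P\in\cP\}$ and $g,y\in K$ such that
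\begin{equation}\label{eqn:system}
g=Ug,\qquad y=Vy+T_0^{2R}S_\ast g,\qquad f^C=S_\ast y.
\end{equation}

We first show that $\cD\subset\cO$. Let $v$ be a finite place. The coefficients in \eqref{eqn:system} are regular at $v$. The first equation gives $e_v(g)\leq e_v(g)/Q+c$, so $e_v(g)\leq2c$ and $e_v(S_\ast g)\leq 2c$. The second gives $e_v(y)\leq\max(e_v(y)/Q+c,\,2c)$, so $e_v(y)\leq 2c$. The third then gives $Ce_v(f)\leq2c$, and therefore $e_v(f)=0$.

Now let $f\in k[t]$ and write $f^C=\sum_e f_et^e$. Let $l\geq1$ be minimal with $Q^{Jl}>\deg f^C$, and put
$$m=Jl,\qquad n=m+l,\qquad T_0=t^{Q^n},\qquad T_j=t^{Q^{jl}}\quad(1\leq j\leq J).$$
We attach a word to each exponent $e<Q^m$. Write
$$e=\sum_{i<m}(a_i+Rb_i)Q^i\quad(0\leq a_i<R,\ 0\leq b_i<r),\qquad c_i:=\sum_{j<J}b_{jl+i}\,r^j\quad(0\leq i<l),$$
and let $\hat e<Q^{n+1}$ be the integer whose digits in base $Q$, starting from the lowest, are
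$$a_0,\ \ldots,\ a_{m-1},\ R+c_0,\ \ldots,\ R+c_{l-1},\ \ast.$$

On monomials of degree less than $Q^{n+1}$, the operator $U$ rotates the $n+1$ digits of the exponent, moving the lowest to the top. So
$$g:=\sum_e f_e\sum_{s=0}^{n}U^s(t^{\hat e})$$
satisfies $g=Ug$. The digit $\ast$ occurs exactly once in $\hat e$. Hence exactly one of the $n+1$ rotations has lowest digit $\ast$, and $T_0^{2R}S_\ast g=\sum_ef_et^{\hat e}$.

The operator $V$ removes the lowest digit of the exponent and executes it as an instruction. For $0\leq s\leq n$, let $e_s$ be the sum of the first $s$ terms of the list
$$a_iQ^i\quad(i=0,\ldots,m-1),\qquad R\sum_{j<J}b_{jl+i}Q^{jl+i}\quad(i=0,\ldots,l-1),$$
so that $e_0=0$ and $e_n=e$. We claim that the exponent of the monomial $V^s(t^{\hat e})$ is
\begin{equation}\label{eqn:run}
\lfloor\hat e/Q^s\rfloor+Q^{n+1-s}e_s\qquad(0\leq s\leq n).
\end{equation}
We argue by induction on $s$. The second term of \eqref{eqn:run} is divisible by $Q$, so the successive steps read the successive digits of $\hat e$. After removing its digit, step $s=i+1\leq m$ adds
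$$a_iQ^n=Q^{n+1-s}\cdot a_iQ^i$$
to the exponent, while step $s=m+i+1$ adds
$$R\sum_{j<J}b_{jl+i}Q^{(j+1)l}=Q^{n+1-s}\cdot R\sum_{j<J}b_{jl+i}Q^{jl+i}.$$
This proves the claim. In particular $V^n(t^{\hat e})=t^{2R+Qe}$, which is killed by $V$ and sent to $t^e$ by $S_\ast$. For $s<n$, the monomial $V^s(t^{\hat e})$ is killed by $S_\ast$. Consequently
$$y:=\sum_ef_e\sum_{s=0}^nV^s(t^{\hat e})$$
completes a solution of \eqref{eqn:system}.

Since $e_s<Q^s$, the exponents \eqref{eqn:run} are less than $Q^{n+1}$. So $g$, $y$, their images under the $S_\delta$, and the $T_j$ all have size $O(Q^n)=O(\size{f}^{1+1/J})$. We conclude by Lemmas \ref{lem:combine} and \ref{lem:monomials}, taking $J$ large.
\end{proof}

\begin{rem}
For fixed $T_j$, the first two equations of \eqref{eqn:system} define a subgroup of $\mathbb{G}_a^{2Q}$ with coordinates $S_\delta g$ and $S_\delta y$. Its rational points have bounded denominators, so it contains no copy of $\mathbb{G}_a$. The first half of the proof is thus an explicit form, uniform in the $T_j$, of the compactness of the local points of a wound group \cite[VI.2.1]{Ost}.
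\end{rem}

The proposition only uses that $K/k(t)$ is separable. Applying it to $1/t$ gives a set $\cD'$ with $k[1/t]\subset\cD'\subset\cO'$. For $N\geq0$, define
$$\cL(N):=\{x\in\cO:\ x/t^N\in\cO'\}.$$
The conditions $x\in\cD$ and $x/t^N\in\cD'$ imply $x\in\cL(N)$. For $N\geq 1$, they hold for all polynomials of degree at most $N$, with witnesses of size $O(N^{1+\epsilon})$.

\subsection{Frobenius powers}
In this subsection, the implied constants depend only on $K$ and $t$.

\begin{lem}\label{lem:frobenius}
There is $N_0$ with the following property. Let $M,P\in\cP$ with $M\geq N_0$, let $x\in\cL(M-1)$ and $z\in\cL(MP-1)$, and put
$$u:=t^{rM}+x^r+t,\qquad \tilde u:=t^{rMP}+z^r+t^P.$$
Then $z=x^P$ if and only if $\tilde u-u$ and $1/\tilde u-1/u$ both lie in $\wp(K)$.
\end{lem}
\begin{proof}
We have $z=x^P$ if and only if $\tilde u=u^P$, so the conditions are necessary. Suppose that they hold. Let $D$ be the divisor of poles of $t$ and put $N=rM$. The divisors of poles of $u$ and $\tilde u$ are $ND$ and $NPD$. Write $\tilde u=u_0^{r^s}$ with $u_0\notin K^r$. Then the divisor of poles of $u_0$ is $N'D$, where $N'=NP/r^s$, and
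$$u_0-u\in\wp(K),\qquad 1/u_0-1/u\in\wp(K).$$
As $\dd u=\dd t$, the multiple zeros of $u$ contribute $O(1)$ to its divisor of zeros, which has degree $dN$. At each simple zero of $u$ the function $u_0$ vanishes, since otherwise $1/u_0-1/u$ would have a simple pole. Hence $dN'\geq dN-O(1)$. Since $N'/N$ is an integral power of $r$, we have $N'\geq N$ if $N_0$ is large.

Suppose that $N'=N$. Then $u_0/u$ has poles only at multiple zeros of $u$, so $h(u_0/u)=O(1)$. At a simple zero of $u$ where $u_0/u$ is a unit, the function $1/u_0-1/u$ has at most a simple pole. It is therefore regular there, and so $u_0/u-1$ vanishes. These places have total degree $dN-O(1)$, which forces $u_0=u$ for large $N_0$. As $r^s=P$, we get $\tilde u=u^P$.

Suppose finally that $N'\geq rN$. Write $u_0-u=y^r-y$, so that the divisor of poles of $y$ is $(N'/r)D$. Write also $u_0=u_1^e$, where $e<r$ is a power of $p$, possibly $1$, and $\dd u_1\neq0$. Put $y_1:=y^{r/e}-u_1$. Then
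$$y_1^e=y^r-u_0=y-u,\qquad \dd y_1=-\dd u_1.$$
Thus the poles of $y_1$ are bounded by $(N'/re)D$, and the divisor of zeros of $\dd u_1$ has degree at most $dN'/(re)+O(1)$.

On the other hand, let $v$ be a zero of $u_0$ with $\ord_vu_0>\ord_vu$. Then $1/u_0-1/u$ has a pole of order $\ord_vu_0$, so this order is divisible by $r$. Hence $p$ divides $\ord_vu_1$, and $\ord_v\dd u_1\geq\ord_vu_1$. The remaining zeros of $u_0$ have total degree at most $dN$, counted with multiplicity. So the divisor of zeros of $\dd u_1$ has degree at least $d(N'-N)/e$. Comparing the two bounds gives $N'(1-2/r)\leq O(1)$, which is impossible for large $N_0$ because $r\geq4$.
\end{proof}

To pass from $\cO$ to $k[t]$, we combine a height bound with a congruence, in the spirit of the weak vertical method of Shlapentokh \cite{ShlBook}.

\begin{lem}\label{lem:vertical}
There is $N_1$ with the following property. Let $N\geq1$ and $M\in\cP$ with $M\geq N_1N$. If $f\in\cL(N)$ and $f^M-f\in(t^M-t)\cO$, then $f\in k[t]$.
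\end{lem}
\begin{proof}
Let $\Phi(t,Y)\in k[t][Y]$ be the minimal polynomial of $f$ over $k(t)$, and suppose that it has degree at least $2$. Its discriminant is non-zero and has degree at most $d^2N$. Let $a\in\mathbb{F}_M$ not be a root of the discriminant. Since $\cO$ is integral over $k[t,f]$, each root of $\Phi(a,Y)$ is the image of $f$ under a $k$-homomorphism $\cO\to\bar k$ sending $t$ to $a$. By the congruence, this root lies in $\mathbb{F}_M$. So the curve $\Phi=0$ has at least $2(M-d^2N)$ smooth $\mathbb{F}_M$-points.

The field $k(t,f)\subset K$ has constant field $k$, and its genus is at most the genus $g_K$ of $K$. Weil's bound now gives $2(M-d^2N)\leq M+1+2g_K\sqrt M$, which is false for large $N_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tight}(i)}
Fix $J\geq2$, and fix $B_0\in\cP$ larger than $1$, $N_0$ and $N_1$. Consider the following conditions on $f\in K$, in which $B\in B_0\cP$, $M=B^J$, and $f_i,z_i$ are unknowns:
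\begin{gather*}
f_0=f_J=f\in\cL(B^{J-1}),\\
f_i\in\cL(M-1),\qquad z_i=f_i^B,\qquad \frac{z_i-f_{i+1}}{t^M-t}\in\cO\qquad(0\leq i<J).
\end{gather*}
We express $z_i=f_i^B$ by $z_i\in\cL(MB-1)$ together with the two conditions of Lemma \ref{lem:frobenius}. We then replace $\cO$ and $\cO'$ by $\cD$ and $\cD'$ throughout, and obtain the powers of $t$ from Lemmas \ref{lem:monomials} and \ref{lem:products}.

If the resulting system is soluble, then $f^M\equiv f$ modulo $t^M-t$, so $f\in k[t]$ by Lemma \ref{lem:vertical}. Conversely, let $f\in k[t]$. Take $B$ minimal with $B^{J-1}\geq\deg f$, and let $f_i$ be the remainder of $f^{B^i}$ modulo $t^M-t$. Then $f_J=f$ and all the conditions hold. The elements tested for membership in $\cD$ or $\cD'$ lie in $k[t]$ or $k[1/t]$ respectively, and everything has size $O(B^{J+1})=O(\size{f}^{(J+1)/(J-1)})$. As $J$ is arbitrary, $k[t]$ is tight. \qed

From now on, $t$ is the element fixed in \S\ref{subsec:main}. What we have proved applies both to $t$ and to $1/t$.

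\begin{cor}\label{cor:operations}
The following sets are tight:
\begin{enumerate}[label=(\roman*)]
\item $k[t]$ and $k[1/t]$;
\item $\{(x,x^P,t^P):\ x\in k[t],\ P\in\cP\}$;
\item $\cO_S$, for every finite non-empty set of places $S$.
\end{enumerate}
\end{cor}
\begin{proof}
We have just seen (i). For (ii), use Lemma \ref{lem:frobenius} with the least $M\in\cP$ exceeding $N_0$ and $\deg x$; then $MP\ll\size{(x^P,t^P)}$. For (iii), Riemann--Roch gives an element $t_1$ whose set of poles is $S$ and which has a pole of order prime to $p$. Then $k[t_1]$ is tight, and $\cO_S$ is a free $k[t_1]$-module of finite rank. The coordinates of $x\in\cO_S$ in a basis are traces of fixed multiples of $x$, so they have size $O(\size{x})$.
\end{proof}

A polynomial $x$ has degree less than $N$ if and only if $tx/t^N\in k[1/t]$. So, once $t^N$ is available, we can impose degree bounds and take remainders modulo polynomials of degree $N$.

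\section{Arrays and the Hadamard product}\label{sec:arrays}

\subsection{Elementary operations}
Write $[N]:=\{0,\ldots,N-1\}$.

\begin{defn}
Let $N_1,\ldots,N_s\in\cP$. An \emph{array of shape} $(N_1,\ldots,N_s)$ is a polynomial $x\in k[t]$ of degree less than $N_1\cdots N_s$. For $i_j\in[N_j]$, its entry $x[i_1,\ldots,i_s]$ is the coefficient of $t^e$ in $x$, where
$$e=i_1+N_1i_2+N_1N_2i_3+\cdots.$$
The \emph{rows} of an array of shape $(B,N)$ are the $N$ words $x[\,\cdot\,,j]$ of length $B$.
\end{defn}

Adjacent axes can be merged or split without changing the polynomial. A relation between arrays always has the monomials $t^{N_j}$ among its arguments. We say that a relation has \emph{cost} $\psi$ if, for every $\epsilon>0$, it has a representation with $w\ll\psi^{1+\epsilon}$.

\begin{lem}\label{lem:elementary}
Let $x$ have shape $(B,N)$. The following operations have the stated costs.
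\begin{enumerate}[label=(\roman*)]
\item Transposition, giving $x'$ of shape $(N,B)$ with $x'[j,i]=x[i,j]$: cost $NB^2$.
\item Padding each row with zeros to a length $B'\geq B$ in $\cP$: cost $NB'^2$.
\item Taking the slice $x[a,\cdot\,]$, when $t^a$ is given for some $a\in[B]$: cost $NB^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Modulo $t^{NB}-t$ we have $(t^{j+Ni})^B\equiv t^{i+Bj}$. So $x'$ is the unique polynomial of degree less than $NB$ with $x'^B\equiv x$, which proves (i). For (ii), transpose $x$, regard the result as an array of shape $(N,B')$, and transpose back. For (iii), the slice is the unique $z$ for which
$$x'=x_-+(t^a)^Nz+(t^a)^Nt^Nx_+$$
with $x_-,z,x_+\in k[t]$, $\deg x_-<aN$ and $\deg z<N$.
\end{proof}

We next define the Hadamard product wastefully. We use Frobenius to substitute one polynomial into another, a device familiar from \cite{Demeyer}.

\begin{lem}\label{lem:naive}
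The graph of the Hadamard product has a representation with $w(\cdot)\ll\size{\cdot}^6$.
\end{lem}
\begin{proof}
Let $N\in\cP$ exceed $\deg x$ and $\deg y$, and put $M=N(N+1)$ and $P=rN^3$. For $i<N$, the coefficient of $t^{(N+1)i}$ in $xy^N$ is $x_iy_i$. For $i\in[N]$ and $a\in[N+1]$, the substitution $t\mapsto t^{N+1}$ sends $t^{i+Na}$ to $t^{(N+1)i+a}$ modulo $t^M-t$. Hence there is a unique polynomial $z$ of degree less than $M$ with
$$z(t^{N+1})\equiv xy^N\bmod(t^M-t),$$
and $x\circ y$ is the remainder of $z$ modulo $t^N$. Moreover, $z(t^{N+1})$ has degree less than $P$, so it is the remainder of $z^P$ modulo $t^P-t^{N+1}$. All these polynomials have degree $O(N^5)$, and we take $N$ minimal.
\end{proof}

\subsection{Conditions on rows}
We will apply the following proposition twice: first with $\kappa=6$, and later with $\kappa$ close to $1$.

\begin{prop}\label{prop:rows}
Let $\Pi$ be a language over the alphabet $k^s$ which is in $\NP$. There is a constant $c(\Pi)$ with the following property. Suppose that $\kappa>1$ and that the graph of the Hadamard product has a representation with $w(\cdot)\ll\size{\cdot}^\kappa$. Then the relation
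$$\big(x_1[i,j],\ldots,x_s[i,j]\big)_{i\in[B]}\in\Pi\quad\text{for all }j\in[N],$$
between arrays $x_1,\ldots,x_s$ of shape $(B,N)$ with $B>1$, has a representation with $w\ll(NB^{c(\Pi)})^\kappa$.
\end{prop}
\begin{proof}
We use the tables from the proof of the Cook--Levin theorem (see e.g.\ \cite[Theorem 7.37]{Sipser}). Take a one-tape nondeterministic machine accepting $\Pi$ in polynomial time, which on accepting returns to the first cell and idles. There are a constant $c_0$ and a finite alphabet $\Gamma$ such that a word of length $B>1$ is in $\Pi$ if and only if there is an $L\times L$ table over $\Gamma$, with $L=B^{c_0}$, satisfying the following conditions:
\begin{itemize}
\item the first and last columns consist of end markers;
\item between these, the first line consists of the initial state, the word, and blanks;
\item every $2\times3$ window belongs to a fixed list;
\item the second cell of the last line holds the accepting state.
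\end{itemize}
Embed $\Gamma$ in $k^m$ for some $m$. We store the $N$ tables, one for each $j$, in $m$ arrays of shape $(L,L,N)$, and we pad each $x_i$ to shape $(L^2,N)$.

Multiplication by $t$ or $t^L$ shifts the tables by one column or one line. So each condition above has the following form: for every index in a box $E$, the entries of certain shifts $z_1,\ldots,z_l$ of our arrays satisfy a fixed relation. Here
$$E=[a_1,a_2)\times[b_1,b_2)\times[N],$$
and each endpoint $a_i,b_i$ differs by a constant from $0$, $B$ or $L$. The indicator array of $E$ is
$$\mathbf 1_E=\frac{t^{a_2}-t^{a_1}}{t-1}\cdot\frac{t^{Lb_2}-t^{Lb_1}}{t^L-1}\cdot\frac{t^{L^2N}-1}{t^{L^2}-1},$$
a fixed rational function of monomials provided by Lemma \ref{lem:products}. As $k$ is finite, any relation on $k^l$ is the zero set of a polynomial $\Phi$. The condition is then the equation $\mathbf 1_E\circ\Phi(z_1,\ldots,z_l)=0$, where the products in $\Phi$ are Hadamard products and its constant term is multiplied by $\mathbf 1_E$.

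This uses a bounded number of Hadamard products of polynomials of degree $O(NL^2)$, and padding of cost $NL^4$. We may take $c(\Pi)=4c_0$.
\end{proof}

\begin{cor}\label{cor:small}
Let $(W_B)_{B\in\cP,\,B>1}$ be a sequence in $k[t]$ whose coefficient lists can be computed in time polynomial in $B$. Then the set of pairs $(t^B,W_B)$ has a representation with $w\ll B^{O(1)}$.
\end{cor}
\begin{proof}
Choose $e\geq1$ with $\deg W_B<B^e$ for all $B$. Let $\Pi$ consist of the coefficient words of the $W_B$, padded to length $B^e$. Apply Proposition \ref{prop:rows} to a single row of length $B^e$, with $\kappa=6$ by Lemma \ref{lem:naive}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tight}(ii)}
The product of polynomials is a convolution, and we want its diagonal part. We isolate the diagonal by moving the exponents into a set without three-term progressions, as Coppersmith and Winograd do for matrix multiplication \cite{CW}. The set is a paraboloid, a variant of the sphere used by Behrend \cite{Behrend}.

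We first explain how to apply a matrix to every row of an array. Let $x$ have shape $(B_1,N)$, let $B_2\in\cP$, and let $W=(W_{ia})$ be a $B_2\times B_1$ matrix over $k$. Put
$$\widehat W:=\sum_{i,a}W_{ia}\,t^{(B_1-1-a)+rB_1i}.$$
Pad $x$ to shape $(rB_1B_2,N)$, multiply by $\widehat W$, and view the product as an array of shape $(rB_1,B_2,N)$. No carries occur, because $2B_1\leq rB_1$. The slice with first index $B_1-1$ is the array of shape $(B_2,N)$ with entries $\sum_aW_{ia}x[a,j]$. By Lemma \ref{lem:elementary}, once $\widehat W$ is given, this operation has cost $N(B_1B_2)^2$.

Now fix $J\geq1$, and let $x,y\in k[t]$. Take $B\in\cP$ with $B\geq2J$ and $B^J>\deg x,\deg y$, and put $C=B^3$. We regard $x$ and $y$ as arrays indexed by $\mathbf i=(i_1,\ldots,i_J)\in[B]^J$, and we write $|\mathbf i|^2=\sum_j i_j^2$. Let $\tilde x$ be the array of shape $(C,rB,\ldots,rB)$ with
$$\tilde x[\,|\mathbf i|^2,\mathbf i\,]=x[\mathbf i]\qquad(\mathbf i\in[B]^J)$$
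and all other entries zero. Define $\tilde y$ in the same way. There are no carries in the product $\tilde x\tilde y$, since $2JB^2\leq C$ and $2B\leq rB$. If $\mathbf a+\mathbf b=2\mathbf i$ and $|\mathbf a|^2+|\mathbf b|^2=2|\mathbf i|^2$, then $|\mathbf a-\mathbf b|^2=0$. Therefore
\begin{equation}\label{eqn:behrend}
(\tilde x\tilde y)[\,2|\mathbf i|^2,2\mathbf i\,]=x[\mathbf i]\,y[\mathbf i].
\end{equation}

It remains to form $\tilde x$ and $\tilde y$ and to extract the entries \eqref{eqn:behrend}. We treat one coordinate at a time. Let $W^+$ be the matrix which moves the entry at $(c,i)\in[C]\times[B]$ to the position $(i,c+i^2)\in[rB]\times[C]$. Let $W^-$ be the matrix which places at $(i,c)\in[B]\times[C]$ the entry found at $(c+2i^2,2i)\in[C]\times[rB]$. Entries moved out of range are discarded, and entries sought out of range are zero.

The polynomial $x^C$ is the array of shape $(C,B,\ldots,B)$ which has $x$ as its slice $c=0$ and vanishes elsewhere. Apply $W^+$ to its first two axes, merged into one, and then move the new first axis to the end by a transposition. The axis of length $C$ is now first again. After $J$ such rounds we have $\tilde x$. Similarly, $J$ rounds with $W^-$ turn $\tilde x\tilde y$ into an array of shape $(C,B,\ldots,B)$ whose entry at $(0,\mathbf i)$ is \eqref{eqn:behrend}. Its slice $c=0$ is $x\circ y$.

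The polynomials $\widehat{W^+}$ and $\widehat{W^-}$ depend only on $B$, not on $J$, and Corollary \ref{cor:small} applies to them. Every array on which we operate has at most $r^JB^{J+3}$ entries, and the number of operations depends only on $J$. So the whole construction has cost $B^{J+c_1}$, with $c_1$ independent of $J$. For the least admissible $B$ we have $B^J\ll\size{(x,y)}$, and the cost is $\size{(x,y)}^{1+c_1/J}$. As $J$ is arbitrary, the graph is tight. \qed

\begin{cor}\label{cor:rows}
The relation in Proposition \ref{prop:rows} has cost $NB^{c(\Pi)}$.
\end{cor}

\section{Proofs of the main theorems}\label{sec:proofs}

The table of a whole computation has quadratic size, which is too large for Theorem \ref{thm:main}. We record one short row for each step instead, and we check the contents of the tapes by sorting these rows, as in the work of Gurevich and Shelah \cite{GS}.

\subsection{Permuting the rows of an array}
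The proof of the next lemma uses the rearrangeable networks of switching theory (see \cite{Benes}).

\begin{lem}\label{lem:permute}
There is a constant $c_2$ such that, for each fixed $J\geq1$, the following relation between arrays $x,x'$ of shape $(B,B^J)$ with $B>1$ has cost $B^{J+c_2}$: the rows of $x'$ are a permutation of the rows of $x$.
\end{lem}
\begin{proof}
A permutation of a product $I\times I'$ of finite sets is a composite of three permutations, of which the first and third change only the coordinate in $I$, and the second changes only the coordinate in $I'$. To see this, form the bipartite multigraph on two copies of $I'$ with one edge for each point, joining its coordinate to that of its image. This graph is regular of degree $|I|$, so by K\H{o}nig's theorem its edges split into perfect matchings indexed by $I$. First give each point the index of its matching, then follow the matching, and then correct the coordinate in $I$. By induction, every permutation of $[B]^J$ is a composite of $2J-1$ permutations which change only the coordinates $1,2,\ldots,J,\ldots,2,1$ respectively.

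Index the entries of $x$ by $(a,i_1,\ldots,i_J)$, where $a$ is the position within a row. A \emph{round} consists of two steps. First, for each $(i_2,\ldots,i_J)$, permute the corresponding $B$ rows arbitrarily and interchange the indices $a$ and $i_1$. This is a fixed $\NP$ condition on pairs of words of length $B^2$, so Corollary \ref{cor:rows} applies to it. Second, move the first axis to the end by Lemma \ref{lem:elementary}. The order of the indices is now $(a,i_2,\ldots,i_J,i_1)$.

Each round permutes the rows. A sequence of $J$ rounds restores the order of the indices and allows arbitrary changes of the coordinates $1,\ldots,J$ in turn. Hence the arrays obtainable from $x$ in $J^2$ rounds are exactly those whose rows are a permutation of the rows of $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} over $K$}
(i) Let $\cT$ be a machine for $A$, and put $s=nd+1$. Let $\cT'$ be the following machine. It starts on blank tapes and guesses a word over $k^s$ ending in a non-zero letter, writing one letter on the input tape at each step. It then rewinds and runs $\cT$, and it idles once $\cT$ has accepted. For $a\in A$, it has an accepting run of length $O(\size{a}+\tau(a))$ in which it guesses a code of $a$.

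Fix $J\geq1$, and let $N=B^J$ with $B\in\cP$, $B>1$. We record a run of $N$ steps in an array $X$ of shape $(B,N)$. The first $s$ entries of row $i$ hold the letter guessed at step $i$, or zero if no letter is guessed. The remaining entries hold the time $i$, the positions of the heads, and the transition used, in a fixed self-delimiting binary notation followed by zeros. The transition includes the old and new states, the symbols read and written, and the moves. All this takes $O(J\log B)$ entries, so it fits when $B$ is large.

For each tape $\mu$ we take a further array $X_\mu$ of the same shape. We impose the following conditions.
\begin{enumerate}[label=(\arabic*)]
\item Every row of $X$ has the format above. The first row has time $0$, the initial state and the initial head positions. The last row has an accepting state.
\item In two consecutive rows of $X$, the time increases by $1$, and the state and the head positions change as prescribed by the first of the two transitions.
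\item The rows of $X_\mu$ are a permutation of those of $X$.
\item Along the rows of $X_\mu$, the pair formed by the position of head $\mu$ and the time increases strictly in lexicographic order.
\item If a row of $X_\mu$ has the same position of head $\mu$ as the preceding row, then it reads on tape $\mu$ the symbol written there by the preceding row. Every other row of $X_\mu$, including the first, reads a blank on tape $\mu$.
\end{enumerate}
Conditions (3)--(5) say that each step reads the symbol last written in the scanned cell, or a blank if the cell has not been visited. So arrays $X_\mu$ satisfying (1)--(5) exist if and only if $X$ records an accepting run of $\cT'$.

Condition (3) is covered by Lemma \ref{lem:permute}. The rows preceding those of $X$ form the array $t^BX\bmod t^{BN}$, and likewise for $X_\mu$. The arrays $1$ and $t^{BN}/t^B$ mark the first and the last row. Hence the other conditions say that the corresponding rows of a fixed number of arrays form a word in a language $\Pi$. This language is decidable in polynomial time and does not depend on $J$. By Corollary \ref{cor:rows}, conditions (1)--(5) together have cost $B^{J+c_3}$, with $c_3$ independent of $J$.

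Finally, take the first $s$ slices of $X$, call them $b$ and $a_{ij}$, and impose the equations \eqref{eqn:code}. If the whole system is soluble, then these polynomials form a word accepted by $\cT$, which is a code of some $a'\in A$. In particular $b\neq0$, and \eqref{eqn:code} gives $a=a'$. Conversely, if $a\in A$, then the system has a solution with $B^J\ll\size{a}+\tau(a)$. So $A$ has cost $(\size{a}+\tau(a))^{1+c_3/J}$, and we take $J$ large.

(ii) Write $a$ and a witness $y$ in the form \eqref{eqn:code}, expand the equations in the basis $\omega_j$, and clear denominators. This gives a fixed system of polynomial equations over $k[t]$, together with the condition that the denominators are non-zero. The machine guesses the polynomials describing $y$, and a B\'ezout relation showing that its input is a code. It then evaluates the equations. For a witness of least size, this takes a bounded number of additions and multiplications of polynomials of degree $O(\size{a}+w(a))$. By Kronecker substitution and fast integer multiplication \cite{SS}, a multitape machine multiplies polynomials of degree $N$ over $k$ in $O(N^{1+\epsilon})$ steps. \qed

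\subsection{Proof of Theorem \ref{thm:main} over $\cO_S$}
A representation over $\cO_S$ becomes one over $K$ when we add the conditions that the parameters and the unknowns lie in $\cO_S$. So (ii) follows from the case of $K$ and Corollary \ref{cor:operations}(iii).

For (i), start from a representation over $K$. By Riemann--Roch, a non-zero ideal of $\cO_S$ of degree $e$ contains a non-zero element of height $e+O(1)$ or less, and every residue class modulo it has a representative of such height. Hence each coordinate $y$ of a witness is a fraction $u/x$ with $u,x\in\cO_S$ of size $O(\size{y})$. After clearing denominators, it remains to express $x\neq0$ with witnesses of size $O(\size{x})$.

We use the standard formula for this (see \cite{MB}). Fix coprime non-zero non-units $\pi_1,\pi_2\in\cO_S$, and consider the equation
$$xz=(1+\pi_1z_1)(1+\pi_2z_2).$$
The right-hand side never vanishes on $\cO_S$. If $x\neq0$, write $(x)=I_1I_2$ with $I_j$ prime to $\pi_j$, and choose $z_j$ of size $O(\size{x})$ with $1+\pi_jz_j\in I_j$. Then $z$ lies in $\cO_S$ and has size $O(\size{x})$. \qed

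\subsection{Proofs of Theorem \ref{thm:AM} and Corollary \ref{cor:exponent}}
Theorem \ref{thm:main} gives $\eta(A)=\nu(A)$ at once, and Theorem \ref{thm:AM} says that one side is finite exactly when the other is.

Let $\alpha\geq1$ be rational. By the nondeterministic time hierarchy theorem \cite{SFM}, there is a binary language which is accepted in nondeterministic time $O(m^\alpha\log m)$ on words of length $m$, but not in time $O(m^\alpha)$. Let $A$ be the set of polynomials $t^m+\sum_{i<m}c_it^i$ for which $c_0\cdots c_{m-1}$ lies in this language. Words and codes can be converted into each other in linear time, so $\nu(A)=\alpha$. \qed

\section{An explicit example}\label{sec:example}

We finish by writing out the system of Proposition \ref{prop:sandwich} for $K=k(t)$ and $J=1$. Here $\cO=k[t]$, so no further step is needed, and Lemma \ref{lem:monomials} can be replaced by the two equations of Pheidas \cite{Pheidas}.

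\begin{prop}
Let $r=q^2$ and $Q=r^2$. An element $f\in k(t)$ is a polynomial if and only if the following equations have a solution $T_j,y_j,z_j,G_\delta,Y_\delta\in k(t)$, where $j\in\{0,1\}$ and $\delta\in[Q]$:
\begin{gather*}
T_j-t=y_j^r-y_j,\qquad t-T_j=tT_j(z_j^r-z_j),\\
\sum_{\delta<Q}t^\delta G_\delta^Q=\sum_{\delta<Q}T_0^\delta G_\delta,\\
\sum_{\delta<Q}t^\delta Y_\delta^Q=\sum_{a<r}\big(T_0^aY_a+T_1^{ra}Y_{r+a}\big)+T_0^{2r}G_{2r},\qquad f^2=Y_{2r}.
\end{gather*}
In that case there is a solution of size $O(\size{f}^2)$.
\end{prop}
\begin{proof}
We first check that the first line forces $T=T_j$ to be $t^P$ with $P\in\cP$. It says that $T\neq 0$ and that $T-t$ and $1/T-1/t$ lie in $\wp(K)$. So $T$ is non-constant, and after extracting $r$-th roots we may assume that $T\notin K^r$. Its zeros and poles away from $0$ and $\infty$ have orders divisible by $r$, so its orders at $0$ and $\infty$ are not divisible by $r$. The two conditions then show that $T$ has a simple pole at $\infty$ and a simple zero at $0$. Thus $T=tz^r$, where $z$ is a unit at both places. Differentiating $y^r-y=t(z-1)^r$ gives $-\dd y/\dd t=(z-1)^r$. At a pole of $z$ of order $e$, the left-hand side has a pole of order at most $e+1<re$. Hence $z$ is constant, and $(z-1)t\in\wp(K)$ forces $z=1$.

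The remaining equations are \eqref{eqn:system} with $J=1$ and $C=2$. We can take $\theta=1$ in \eqref{eqn:poles}. The argument of Proposition \ref{prop:sandwich} then shows that $f^2$ has at most simple poles at finite places, so $f\in k[t]$. Conversely, the solution constructed there has size $O(\size{f}^2)$.
\end{proof}

\end{document}
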